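\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,url}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\hhat}{\hat h}
\newcommand{\muhat}{\hat\mu}
\newcommand{\Kbar}{\bar K}
\newcommand{\Ebar}{\bar E}
\newcommand{\len}{\operatorname{len}}
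\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lead}{\operatorname{lead}}

\begin{document}

\title[Small points and inseparable reduction]
{The dynamical Manin--Mumford and Bogomolov conjectures for maps with maximally inseparable reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an endomorphism of $\PP^N$ of degree $d\ge2$ over a number field $K$. Suppose that for each prime power $q$ exactly dividing $d$, some good reduction of $f$ factors through the $q$-power Frobenius map. This holds for lifts of Frobenius, and for a positive proportion of the maps over $\QQ$ of any given dimension and degree. We prove: (1) The dynamical Manin--Mumford and Bogomolov conjectures are true for $f$. (2) If $d$ is a prime power, then a non-preperiodic $K$-subvariety of degree $D$, of any dimension, has essential minimum at least $D^{-1-o(1)}$. (3) The exponent $1$ in (2) is best possible for every such~$f$.
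\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
\label{section:introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We begin with a standard consequence of a theorem of Fakhruddin \cite[Theorem~5.1]{Fak03}.

\begin{proposition}
\label{proposition:dense}
Let $K$ be a number field, and let $f:\PP^N\to\PP^N$ be a morphism given by forms of degree $d\ge2$ with coefficients in $K$. If a subvariety $V\subset\PP^N$ is preperiodic, that is, if $f^i(V)=f^j(V)$ for some $i\ne j$, then the preperiodic points of $f$ in $V$ are Zariski dense in $V$.
\end{proposition}

The preperiodic points are the zeros of the canonical height $\hhat_f$ of Call and Silverman~\cite{CS}, so Proposition~\ref{proposition:dense} implies that the following quantity vanishes on preperiodic subvarieties.

\begin{definition}
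A \emph{$K$-variety} is a reduced and irreducible closed subscheme $V$ of $\PP^N_K$. Its degree is the sum of the degrees of its geometric components, and its \emph{essential minimum} is
\[
  \muhat_f(V)=\inf\Bigl\{\theta : \{P\in V(\Kbar):\hhat_f(P)\le\theta\}
  \text{ is Zariski dense in $V$}\Bigr\}.
\]
\end{definition}

The essential minimum is finite and satisfies $\muhat_f(f(V))=d\,\muhat_f(V)$. A $K$-variety is preperiodic if and only if its geometric components are.

Zhang~\cite{Zh95,Zh06} conjectured two converses to Proposition~\ref{proposition:dense}. The \emph{dynamical Manin--Mumford conjecture} says that a subvariety with a dense set of preperiodic points is preperiodic. The stronger \emph{dynamical Bogomolov conjecture} draws the same conclusion from $\muhat_f(V)=0$. Some restriction on $f$ is needed, since elliptic curves with complex multiplication give counterexamples~\cite{GTZ}. In this paper we prove both conjectures, in every dimension and degree, under a condition at the primes dividing~$d$.

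\begin{definition}
Let $\gp$ be a prime of $K$ with residue field $k$ of characteristic~$p$, and let $q>1$ be a power of $p$. We say that $f$ has \emph{$q$-inseparable reduction} at $\gp$ if, after a linear change of coordinates over $K$, we can write $f=[F_0:\cdots:F_N]$ with $\gp$-integral forms whose reductions have no common zero in $\PP^N(\bar k)$ and satisfy
\[
  \bar F_i\in k[x_0^q,\ldots,x_N^q]\quad\text{for $0\le i\le N$.}
\]
We say that $f$ has \emph{maximally inseparable reduction} if for each $p\mid d$ it has $p^{\ord_p(d)}$-inseparable reduction at some prime above $p$.
\end{definition}

Both properties persist when $K$ is enlarged. Our first result therefore applies to all subvarieties defined over $\Kbar$.

\begin{theorem}
\label{theorem:bogomolov}
Suppose that $f$ has maximally inseparable reduction. For a $K$-variety $V\subset\PP^N$, the following are equivalent.
\begin{itemize}
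\item[(a)] $V$ is preperiodic.
\item[(b)] The preperiodic points in $V$ are Zariski dense in $V$.
\item[(c)] $\muhat_f(V)=0$.
\end{itemize}
\end{theorem}

If $d$ is a prime power, the hypothesis involves only one prime, and it implies that an iterate of $f$ is a lift of Frobenius. In this case we can say how large the essential minimum is.

\begin{theorem}
\label{theorem:lehmer}
Suppose that $d$ is a prime power and that $f$ has maximally inseparable reduction. There is a constant $c=c(f,K)$ such that every non-preperiodic $K$-variety $V\subset\PP^N$ of degree $D$ and codimension $s$ satisfies
\[
  \muhat_f(V)\ge\frac1D\exp\Bigl(-c\,(\log 2D)^{s/(s+1)}\Bigr).
\]
\end{theorem}

We deduce Theorem~\ref{theorem:bogomolov} from the next result, which needs only one prime and any amount of inseparability. It says that the iterates of $f$ have exponentially large degree on every positive-dimensional subvariety of essential minimum zero.

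\begin{theorem}
\label{theorem:oneprime}
Suppose that $f$ has $q$-inseparable reduction at $\gp$. There is a constant $c=c(f,K,\gp)$ with the following property. Let $V$ be a $K$-variety of dimension $r<N$ with $\muhat_f(V)=0$, and put
\[
  D_j=\deg f^j(V)\quad\text{and}\quad
  \gamma_j=\deg\bigl(f^j:V\to f^j(V)\bigr).
\]
Then for every sufficiently large $j$ there is an integer $m_j$ with
\[
  1\le m_j\le c\,(\log 2D_j)^N\quad\text{and}\quad q^{rj}\mid m_j\gamma_j.
\]
\end{theorem}

\begin{example}
\label{example:maps}
Let $d_0$ be the product of the primes dividing $d$. For arbitrary forms $G_i\in\ZZ[x_0,\ldots,x_N]$ of degree $d$, the map
\[
  f=[x_0^d+d_0G_0:\cdots:x_N^d+d_0G_N]
\]
has maximally inseparable reduction. So for every $N$ and $d$, Theorem~\ref{theorem:bogomolov} covers a positive proportion of the maps with integer coefficients. By weak approximation over $\QQ(i)$, it also covers a dense subset of the space of complex endomorphisms.
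\end{example}

Here are some consequences for points of small height, together with the fact that the exponent of $D$ in Theorem~\ref{theorem:lehmer} is the correct one.

\begin{corollary}
\label{corollary:points}
Suppose that $f$ has maximally inseparable reduction.
\begin{itemize}
\item[(a)] For every closed subset $X\subset\PP^N_{\Kbar}$ there is an $\epsilon>0$ such that the points $P\in X(\Kbar)$ with $\hhat_f(P)\le\epsilon$ lie in a finite union of preperiodic subvarieties of $X$.
\item[(b)] If the iterated preimages of a point of $\PP^N(\Kbar)$ meet a $K$-variety $V$ of positive dimension in a Zariski dense set, then $V$ is preperiodic.
\item[(c)] If $d$ is a prime power, then every non-preperiodic $P\in\PP^N(\Kbar)$ of degree $D=[K(P):K]$ satisfies
\[
  \hhat_f(P)\ge\frac1D\exp\Bigl(-c\,(\log 2D)^{N/(N+1)}\Bigr).
\]
\item[(d)] There are non-preperiodic $K$-varieties $V$ of arbitrarily large degree for which $\deg(V)\muhat_f(V)$ remains bounded.
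\end{itemize}
\end{corollary}

\begin{remark}
Our argument shares a classical congruence with the proof by Salerno and Silverman \cite[Theorem~4]{SS} that a germ in $x^p+px^{p+1}\ZZ_p[\![x]\!]$ has an integral B\"ottcher coordinate. They replace the usual limit formula by a recursion, and they observe that the division by $p$ in each step is absorbed by the congruence
\begin{equation}
  \label{eqn:frob}
  G(x^p)\equiv G(x)^p\pmod p.
\end{equation}
We apply this congruence to the local equations of a subvariety. It shows that $f^j(V)$ lies in a thin $p$-adic tube, and a determinant argument shows that a variety of small height cannot have many sheets in such a tube. For Theorem~\ref{theorem:lehmer} we need finer information, which comes from a recursion for the quotient $(G\circ f-G^q)/p$; see Lemma~\ref{lemma:recursion}. The maps in Example~\ref{example:maps} are analogues in several variables of the germs that are said in~\cite{SS} to have ``very good reduction.''
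\end{remark}

The paper is organized as follows. Section~\ref{section:earlier} compares our results with the literature. Section~\ref{section:local} counts the forms that are $p$-adically small on a subvariety, and Section~\ref{section:determinant} turns this count into a height inequality. Theorems~\ref{theorem:oneprime}, \ref{theorem:bogomolov} and~\ref{theorem:lehmer} are proved in Sections~\ref{section:oneprime}, \ref{section:bogomolov} and~\ref{section:lehmer}, and Corollary~\ref{corollary:points} in Section~\ref{section:points}. Section~\ref{section:questions} lists questions that we leave open.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Earlier and Related Work}
\label{section:earlier}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Zhang's conjectures are modeled on the cases of tori and abelian varieties, where the Bogomolov statement is due to Ullmo and Zhang~\cite{Ul,ZhTori,Zh98}. Ghioca, Nguyen and Ye~\cite{GNY} treated endomorphisms of $(\PP^1)^n$, and Ji and Yap~\cite{JY} give uniform results in that setting. For the Manin--Mumford statement, there are results of Fakhruddin~\cite{Fak14} on maps with algebraically independent coefficients, of Dujardin, Favre and Ruggiero~\cite{DFR} on polynomial maps of the plane, and of Gauthier and Zhang~\cite{GZ} on the analogous problem for automorphisms of H\'enon type.

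The closest predecessor of Theorem~\ref{theorem:bogomolov} is the following result, which Xie proved using perfectoid spaces. See also Medvedev and Scanlon~\cite{MS} for an approach through difference fields.

\begin{theorem}[Xie \cite{Xie}]
\label{theorem:xie}
Let $f$ be an endomorphism of $\PP^N$ over $\CC_p$ whose reduction is the $q$-power Frobenius map. If the periodic points in an irreducible subvariety $V$ are Zariski dense in $V$, then $V$ is periodic.
\end{theorem}

Xie also treats a single branch of a backward orbit, and he allows transcendental coefficients, which we do not. On the other hand, a lift of Frobenius has just one periodic point in each residue class, while such a class typically contains infinitely many preperiodic points. Theorem~\ref{theorem:xie} says nothing about these, or about points of small positive height. Theorem~\ref{theorem:bogomolov} covers both, and it does not require the degree to be a prime power. For $N\ge3$, we know of no earlier proof of either conjecture for a set of maps over $\QQ$ of positive density.

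Theorem~\ref{theorem:lehmer} belongs to the study of Lehmer's problem. Dobrowolski~\cite{Do} used~\eqref{eqn:frob} at many primes to prove that $h(\alpha)\ge D^{-1-o(1)}$ for a non-zero algebraic number $\alpha$ of degree $D$ that is not a root of unity. His method was extended to tori by Amoroso and David~\cite{AD99,AD00} and to abelian varieties with complex multiplication by David and Hindry~\cite{DH}. In these cases their bounds are sharper than ours, but they depend on the group law and on having many commuting lifts of Frobenius.

For maps of $\PP^1$, the dynamical Lehmer conjecture \cite[Conjecture~3.25]{ADS} predicts that $\hhat_f(P)\gg D^{-1}$ for non-preperiodic $P$. Habegger and Schmidt~\cite{HS} proved a bound of order $D^{-2}$ for certain hyperbolic postcritically finite polynomials of prime power degree. Mello recently showed that one prime is enough to reach $D^{-1-o(1)}$, both for polynomials in one variable that lift Frobenius~\cite{Me1} and for elliptic curves with a supersingular prime~\cite{Me2}. The use of a run of about $\sqrt{\log D}$ consecutive iterates appears in~\cite{Me1}, and we claim no novelty for the case $N=1$. What Theorem~\ref{theorem:lehmer} adds is all $N$ and subvarieties of all dimensions. In positive dimension, even the inequality $\muhat_f(V)>0$ appears to be new.

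\begin{remark}
Several of our tools have classical sources. The determinant form of Dobrowolski's argument is due to Cantor and Straus~\cite{CaS}. Bombieri and Zannier~\cite{BZ} used~\eqref{eqn:frob} for the Bogomolov problem on tori, and Galateau~\cite{Ga} used the inseparability of multiplication by $p$ on abelian varieties. Products of iterates as in Lemma~\ref{lemma:span} were used by Baker~\cite{Ba} and Looper~\cite{Lo}. The operator $\delta$ in Section~\ref{section:lehmer} is a $p$-derivation, as in Buium's work~\cite{Bu} on the Manin--Mumford conjecture. Proposition~\ref{proposition:hilbert} is a $p$-adic analogue of Chardin's bound for Hilbert functions~\cite{Ch}.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Forms that are small on a subvariety}
\label{section:local}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

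Let $E=K_\gp$, with ring of integers $\Ocal$, uniformizer $\varpi$ and residue field~$k$. Let $v$ be the valuation on $\Ebar$ with $v(\varpi)=1$. Points of $\PP^N(\Ebar)$ are written in \emph{normalized} coordinates, meaning that the least valuation of a coordinate is $0$. We write $x=(x_0,\ldots,x_N)$. A subscript $L$ denotes the part of degree $L$ of a graded module, and $\len$ denotes length.

Let $U\subset\PP^N_E$ be a reduced closed subscheme of pure dimension $r$. We write $\Ucal$ for its closure in $\PP^N_\Ocal$ and $\bar U$ for the special fiber of $\Ucal$, which also has pure dimension $r$. For a form $G$, put
\[
  \nu_U(G)=\inf_{P\in U(\Ebar)}v\bigl(G(P)\bigr).
\]
For $\lambda\ge0$, let $J_\lambda(U)\subset\Ocal[x]$ be the homogeneous ideal whose forms are those with $\nu_U(G)\ge\lambda$. For an integer $t\ge1$, let
\[
  \Lambda_t(U,L)=\len_\Ocal\bigl(\Ocal[x]_L/J_t(U)_L\bigr).
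\]
We will be able to estimate this length as $L\to\infty$, but we need it for $L$ about as small as $\deg U$. The next result makes the passage with no error term.

\begin{proposition}
\label{proposition:hilbert}
The limit $\ell_t(U)=\lim_{L\to\infty}\Lambda_t(U,L)/\binom{L+r}{r}$ exists, and
\[
  \Lambda_t(U,L)\le\ell_t(U)\binom{L+r}{r}\quad\text{for every $L\ge0$.}
\]
\end{proposition}

\begin{proof}
We first note that $J_\lambda(U)$ commutes with a finite unramified extension $\Ocal'$ of $\Ocal$. Indeed, write a form over $\Ocal'$ as $G=\sum\omega_iG_i$, where $(\omega_i)$ is an $\Ocal$-basis of $\Ocal'$ and $G_i\in\Ocal[x]$. Then $G_i$ is the trace of $\omega_i^*G$, where the dual basis $(\omega_i^*)$ lies in $\Ocal'$. Since $\nu_U$ is Galois invariant, we get $\nu_U(G_i)\ge\nu_U(G)$. So we are free to enlarge $k$.

We may thus choose linear forms $y=(y_0,\ldots,y_r)$ over $\Ocal$ with no common zero on $\bar U$. The homogeneous coordinate ring $R$ of $\Ucal$ is then a finite torsion-free $\Ocal[y]$-module of rank $\Delta=\deg U$. Let $\Omega$ be an algebraic closure of $\Ebar(y)$, and extend the Gauss valuation of $\Ebar(y)$ to a valuation $v$ on $\Omega$. Let $\sigma_1,\ldots,\sigma_\Delta:R\to\Omega$ be the $\Ocal[y]$-algebra homomorphisms. For $G\in\Ocal[x]_L$ we have
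\begin{equation}
  \label{eqn:charpoly}
  \prod_{a=1}^\Delta(Z-\sigma_aG)=Z^\Delta+\beta_1Z^{\Delta-1}+\cdots+\beta_\Delta
  \quad\text{with $\beta_i\in\Ocal[y]_{iL}$.}
\end{equation}
If we specialize $y$ to a normalized vector, the roots of~\eqref{eqn:charpoly} become the values of $G$ at the points of the cone over $U$ lying above that vector, and these points are normalized. Every normalized point of $U$ arises in this way. Two applications of the Newton polygon now give
\begin{equation}
  \label{eqn:spectral}
  \nu_U(G)=\min_i\frac{v(\beta_i)}{i}=\min_a v(\sigma_aG).
\end{equation}
In particular, the finite values of $\nu_U$ lie in $\eta\ZZ$, where $\eta=1/\Delta!$.

For $\lambda\in\eta\ZZ$ with $0\le\lambda<t$, let $M^\lambda=J_\lambda(U)/J_{\lambda+\eta}(U)$. This is a subquotient of $R$ killed by $\varpi$, so it is a finitely generated graded $k[y]$-module. Let $\rho_\lambda$ be its rank. Since $\Lambda_t(U,L)=\sum_\lambda\dim_kM^\lambda_L$, the limit $\ell_t(U)$ exists and equals $\sum_\lambda\rho_\lambda$. It remains to prove that
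\begin{equation}
  \label{eqn:piece}
  \dim_kM^\lambda_L\le\rho_\lambda\binom{L+r}{r}.
\end{equation}

Write $M=M^\lambda$. After enlarging $k$ and making a linear change in $y$, we may assume that the sheaf on $\PP^r_k$ attached to $M$ is free at the point $z=[1:0:\cdots:0]$. Let $\ga=(y_1,\ldots,y_r)$. The space of jets of order $L$ of this sheaf at $z$ has dimension $\rho_\lambda\binom{L+r}{r}$. So if~\eqref{eqn:piece} fails, there are a non-zero $\bar G\in M_L$ and a form $H\in k[y]$ with
\begin{equation}
  \label{eqn:jet}
  H\bar G\in\ga^{L+1}M\quad\text{and}\quad H\notin\ga.
\end{equation}

Choose $\theta\in\Ebar$ with $v(\theta)=\lambda$, and let $\Omega_0$ be the residue field of $\Omega$. Sending $G$ to the residue of $\sigma_a(G)/\theta$ defines a $k[y]$-linear map $\tau_a:M\to\Omega_0$. By~\eqref{eqn:spectral}, a non-zero homogeneous element of $M$ is not killed by all of the $\tau_a$. By~\eqref{eqn:charpoly}, for an element of degree $n$, the $i$th elementary symmetric function of its images under $\tau_1,\ldots,\tau_\Delta$ lies in $\bar k[y]_{in}$. In particular, every element of $\tau_a(M)$ is integral over $\bar k[y]$.

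Let $o$ be a valuation on $\Omega_0$ extending the $\ga$-adic order on $\bar k[y]$. (If $r=0$, take the trivial valuation.) Then $o\ge0$ on $\tau_a(M)$, so~\eqref{eqn:jet} gives $o(\tau_a\bar G)\ge L+1$ for all $a$. The $i$th elementary symmetric function of the $\tau_a\bar G$ is therefore a form of degree $iL$ lying in $\ga^{i(L+1)}\bar k[y]$, so it is zero. Hence $\tau_a\bar G=0$ for all $a$. This contradiction proves~\eqref{eqn:piece}.
\end{proof}

We next express $\ell_t$ in local terms. For an irreducible subvariety $C\subset\PP^N_k$ of dimension $r$, let $A_C$ be the local ring of $\PP^N_\Ocal$ at the generic point of $C$, and let $\gm_C$ be its maximal ideal. The ring $A_C$ is regular of dimension $N-r+1$.

Let $V\subset\PP^N_E$ be reduced of pure dimension $r$, with closure $\Vcal$. The normalization $\Vcal'\to\Vcal$ is a finite map. Each component of the special fiber of $\Vcal'$ gives a discrete valuation $w$ on the function field of a component of $V$, which we scale so that $w(\varpi)=1$. Let $\Sigma(V)$ be the finite set of these valuations. Each $w\in\Sigma(V)$ lies over the generic point of a component $C_w$ of $\bar V$. We write $e_w^{-1}\ZZ$ for its value group and $n_w$ for the degree of its residue field over $k(C_w)$. The multiplicity of a component $C$ in $\bar V$ satisfies
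\begin{equation}
  \label{eqn:mult}
  \begin{gathered}
  \mult_C(V):=\len(\Ocal_{\Vcal,C}/\varpi)=\sum_{C_w=C}e_wn_w,\\
  \sum_C\mult_C(V)\deg C=\deg V.
  \end{gathered}
\end{equation}
The first formula is \cite[Example~1.2.3]{Fu}, and the second holds because $\Vcal$ is flat over $\Ocal$.

Now suppose that $f$ has \emph{good reduction}, in the sense that it is given by a tuple $F=(F_0,\ldots,F_N)$ of forms over $\Ocal$ whose reductions have no common zero. Then $f$ is a finite endomorphism of $\PP^N_\Ocal$, and $F$ preserves normalized coordinates. For $w\in\Sigma(V)$ and $j\ge0$, the variety $C=\bar f^j(C_w)$ is a component of the special fiber of $f^j(V)$, and we define an $\gm_C$-primary ideal
\[
  I_t(w,j)=\bigl\{g\in A_C:w(g\circ f^j)\ge t\bigr\}.
\]
Note that $I_t(w,j)^T\subset I_{tT}(w,j)$ for every $T\ge1$.

\begin{lemma}
\label{lemma:localize}
Let $S$ be a finite set of non-negative integers, and let $U=\bigcup_{j\in S}f^j(V)$. For each component $C$ of $\bar U$, let $I_C$ be the intersection of the ideals $I_t(w,j)$ with $j\in S$ and $\bar f^j(C_w)=C$. Then
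\[
  \ell_t(U)\le\sum_C\len(A_C/I_C)\deg C.
\]
\end{lemma}

\begin{proof}
Let $J$ be the homogeneous ideal of forms whose germ at each $C$ lies in $I_C$. By the associativity formula for multiplicities, the length of $(\Ocal[x]/J)_L$ divided by $\binom{L+r}{r}$ tends to $\sum_C\len(A_C/I_C)\deg C$. So it suffices to show that $J\subset J_t(U)$.

Let $G\in J_L$ and $j\in S$. Then $\varpi^{-t}G\circ F^j$ is a rational section of $\Ocal(d^jL)$ on the normal scheme $\Vcal'$. It is regular on the generic fiber and at every $w\in\Sigma(V)$, so it is regular everywhere. Every point of $V(\Ebar)$ lifts to an integral point of $\Vcal'$. Hence $\nu_V(G\circ F^j)\ge t$, which says that $\nu_{f^j(V)}(G)\ge t$.
\end{proof}

We will also need the following elementary bound.

\begin{lemma}
\label{lemma:power}
Let $A$ be a regular local ring of dimension $n$, and let $I$ be an ideal of finite colength. Then $\len(A/I^T)\le T^n\len(A/I)$ for all $T\ge1$.
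\end{lemma}

\begin{proof}
The associated graded ring of $A$ is a polynomial ring in $n$ variables. For $g\ne0$, let $\lead(g)\in\NN^n$ be the exponent of the lexicographically first monomial in the initial form of $g$. Then $\lead(gg')=\lead(g)+\lead(g')$, and the colength of an ideal is the number of elements of $\NN^n$ that are not leading exponents of its elements. If $\mathbf a\notin\lead(I^T)$, then $\lfloor\mathbf a/T\rfloor\notin\lead(I)$. The map $\mathbf a\mapsto\lfloor\mathbf a/T\rfloor$ is $T^n$-to-one, and the lemma follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A determinant estimate}
\label{section:determinant}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We return to the number field $K$, and we assume that $f$ is given by a tuple $F$ with good reduction at $\gp$. The notation of Section~\ref{section:local} is applied to subschemes of $\PP^N_K$ by extending scalars to $E$. The positive constants $c_1,c_2,\ldots$ depend only on $F$, $K$ and $\gp$.

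\begin{lemma}
\label{lemma:span}
For $L\ge1$, the space $K[x]_L$ is spanned by forms that are products of at most $c_1\log 2L$ coordinates of the iterates $F^0,F^1,F^2,\ldots\,$.
\end{lemma}

\begin{proof}
The $F_i$ have no common zero, so $K[x]$ is generated as a module over $K[F_0,\ldots,F_N]$ by the monomials of degree at most some $L_0$. Thus $K[x]_L$ is spanned by forms $M\cdot(G\circ F)$, where $M$ is a monomial of degree at most $L_0$ and $\deg G\le L/d$. Induction on $L$ gives products with at most $L_0(1+\log_dL)$ factors.
\end{proof}

\begin{proposition}
\label{proposition:key}
Let $U\subset\PP^N_K$ be a union of distinct $K$-varieties of the same dimension $r<N$, each with essential minimum at most $\mu$, and let $\Delta=\deg U$. If $t\ge1$ is an integer such that
\begin{equation}
  \label{eqn:thin}
  \ell_t(U)\le2^{-N-1}t\Delta,
\end{equation}
then
\[
  t\le c_2(\Delta\mu+\log2\Delta).
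\]
\end{proposition}

\begin{proof}
Let $L=2\Delta$, and let $n$ be the dimension of the space of restrictions to $U$ of forms of degree $L$. Then $n\le(L+1)^N$. A general linear projection maps $U$ onto a hypersurface of degree $\Delta$ in $\PP^{r+1}$, so
\[
  n\ge\sum_{i=0}^{\Delta-1}\binom{L-i+r}{r}
  \ge\Delta\binom{\Delta+r}{r}
  \ge2^{-r}\Delta\binom{L+r}{r}.
\]
Proposition~\ref{proposition:hilbert} and~\eqref{eqn:thin} now give $\Lambda_t(U,L)\le tn/2$.

Let $\epsilon>0$. The points of canonical height at most $\mu+\epsilon$ are Zariski dense in $U_{\Kbar}$. So we can choose $n$ such points $P_1,\ldots,P_n$, and $n$ of the products $G_1,\ldots,G_n$ from Lemma~\ref{lemma:span}, such that the matrix
\[
  \Phi=\bigl(G_a(P_b)\bigr)_{1\le a,b\le n}
\]
is invertible. Here we have fixed coordinates for the $P_b$ in a number field $K'\supset K$. We will apply the product formula to $\det\Phi$.

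For a place $u$ of $K'$, let $\Gcal_u(P)=\lim d^{-j}\log\|F^j(P)\|_u$, where $\|\cdot\|_u$ is the maximum norm. The usual telescoping sum gives
\[
  \bigl|\Gcal_u(P)-\log\|P\|_u\bigr|\le\kappa_u,
\]
where $\kappa_u$ depends only on the place of $K$ below $u$ and is zero at the primes of good reduction. With the weights $[K'_u:\QQ_u]/[K':\QQ]$, the sum of the $\Gcal_u(P)$ is $\hhat_f(P)$. Since $\log\|F^j(P)\|_u\le d^j\Gcal_u(P)+\kappa_u$, we have
\[
  \log|G_a(P)|_u\le L\Gcal_u(P)+\kappa_uc_1\log2L.
\]
Hence
\begin{equation}
  \label{eqn:allplaces}
  \log|\det\Phi|_u\le L\sum_b\Gcal_u(P_b)+n\kappa_uc_1\log2L+\log\max\{1,|n!|_u\}.
\end{equation}

If $u\mid\gp$, we can do better. Embed $K'$ in $\Ebar$ according to $u$, and let $\Phi'$ be the matrix obtained from $\Phi$ by normalizing the $P_b$. The $G_a$ are $\gp$-integral, so they define a linear map
\[
  \Ocal^n\longrightarrow\Ocal[x]_L/J_t(U)_L.
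\]
Let $Q$ be a matrix whose rows form a basis of its kernel. Then $v(\det Q)\le\Lambda_t(U,L)\le tn/2$, while every entry of $Q\Phi'$ has valuation at least $t$. Therefore $v(\det\Phi')\ge tn/2$. Since $\kappa_u=0$, this says that
\begin{equation}
  \label{eqn:placep}
  \log|\det\Phi|_u\le L\sum_b\Gcal_u(P_b)+\frac{tn}{2}\log|\varpi|_u.
\end{equation}

We use~\eqref{eqn:placep} for $u\mid\gp$ and~\eqref{eqn:allplaces} at the other places, take the weighted sum, and divide by $n$. The result is
\[
  \frac t2\cdot\frac{\log\#k}{[K:\QQ]}\le L(\mu+\epsilon)+c_3\log2L+N\log(L+1).
\]
Letting $\epsilon\to0$ finishes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{theorem:oneprime}}
\label{section:oneprime}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{proof}[Proof of Theorem~$\ref{theorem:oneprime}$]
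A linear change of coordinates does not affect degrees or canonical heights, so we may assume that $F$ is as in the definition of $q$-inseparable reduction. Put $V_j=f^j(V)$. We will show that the theorem holds with
\[
  m_j=\min_C\mult_C(V_j),
\]
where $C$ runs over the components of $\bar V_j$.

The field $k$ is perfect, so every element of $k[x_0^q,\ldots,x_N^q]$ is a $q$th power. By induction on $j$, for every form $G\in\Ocal[x]$ there is a form $H\in\Ocal[x]$ with
\begin{equation}
  \label{eqn:frobj}
  G\circ F^j\equiv H^{q^j}\pmod\varpi.
\end{equation}

We first prove the divisibility. Specialization of cycles commutes with proper push-forward \cite[Proposition~1.4 and \S20.3]{Fu}. Applied to the equality $f^j_*[V]=\gamma_j[V_j]$, this gives
\[
  \gamma_j\mult_C(V_j)=\sum_{\bar f^j(C')=C}\mult_{C'}(V)\,\bigl[k(C'):k(C)\bigr]
\]
for every component $C$ of $\bar V_j$, the sum being over components $C'$ of $\bar V$. By~\eqref{eqn:frobj}, the image of $k(C)$ in $k(C')$ consists of $q^j$th powers. The field $k(C')$ has transcendence degree $r$ over the perfect field $k$, so its subfield of $q^j$th powers has index $q^{rj}$. Thus $q^{rj}$ divides each term of the sum, and so $q^{rj}\mid m_j\gamma_j$.

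We next bound $m_j$. Let $j$ be so large that $q^j\ge e_w$ for every $w\in\Sigma(V)$. Let $w\in\Sigma(V)$, let $C=\bar f^j(C_w)$, and let $g\in\gm_C$. Applying~\eqref{eqn:frobj} to the numerator and denominator of $g$, we can write
\[
  g\circ f^j=h^{q^j}+\varpi h'\quad\text{with $h,h'\in A_{C_w}$.}
\]
The left-hand side is not a unit, so neither is $h$. Hence $w(h)\ge1/e_w$ and $w(g\circ f^j)\ge1$. This proves that $\gm_C\subset I_1(w,j)$, and so $\gm_C^t\subset I_t(w,j)$ for all $t\ge1$. Lemmas~\ref{lemma:localize} and~\ref{lemma:power} and formula~\eqref{eqn:mult} give
\[
  \ell_t(V_j)\le t^{N+1}\sum_C\deg C\le\frac{t^{N+1}D_j}{m_j}.
\]

Now take $t=\lfloor c_2\log2D_j\rfloor+1$. Since $\muhat_f(V_j)=0$, the conclusion of Proposition~\ref{proposition:key} is false for $U=V_j$ and $\mu=0$. So the hypothesis~\eqref{eqn:thin} must fail, which forces
\[
  m_j<2^{N+1}t^N\le c_4(\log2D_j)^N.\qedhere
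\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{theorem:bogomolov}}
\label{section:bogomolov}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We use the following familiar form of Northcott's theorem.

\begin{lemma}
\label{lemma:northcott}
For each integer $B\ge1$, there are only finitely many $K$-varieties $V\subset\PP^N$ with $\deg V\le B$ and $\muhat_f(V)\le B$.
\end{lemma}

\begin{proof}
A variety of degree at most $B$ is the zero set of the space $W$ of forms of degree $B$ that vanish on it. Over $\Kbar$, the space $W$ is the common kernel of the evaluation maps at the points of $V$ of canonical height at most $B+1$, and at most $\binom{B+N}{N}$ of these points are needed. The points have bounded Weil height, so $W$ is a $K$-rational point of bounded height on one of finitely many Grassmannians. There are only finitely many such $W$.
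\end{proof}

\begin{proof}[Proof of Theorem~$\ref{theorem:bogomolov}$]
Proposition~\ref{proposition:dense} says that (a) implies (b), and (b) clearly implies (c). So suppose that $\muhat_f(V)=0$. We may assume that $r=\dim V<N$. With $D_j$ and $\gamma_j$ as in Theorem~\ref{theorem:oneprime}, the projection formula gives
\begin{equation}
  \label{eqn:projection}
  \gamma_jD_j=d^{rj}D_0.
\end{equation}

Write $d=q_1\cdots q_n$ as a product of powers of distinct primes, and apply Theorem~\ref{theorem:oneprime} once for each $q_i$. For all large $j$ we obtain positive integers $m_{1,j},\ldots,m_{n,j}$, each at most $c(\log2D_j)^N$, with $q_i^{rj}\mid m_{i,j}\gamma_j$. The $q_i$ are coprime, so
\[
  d^{rj}\mid m_{1,j}\cdots m_{n,j}\,\gamma_j.
\]
Together with~\eqref{eqn:projection}, this yields
\[
  D_j\le D_0\,m_{1,j}\cdots m_{n,j}\le D_0\,c^n(\log2D_j)^{nN}.
\]
Hence the degrees $D_j$ are bounded. All of the $K$-varieties $f^j(V)$ have essential minimum zero, so by Lemma~\ref{lemma:northcott} only finitely many of them are distinct. Thus $V$ is preperiodic.
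\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{theorem:lehmer}}
\label{section:lehmer}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $d$ is a power of $p$, and $f$ has $d$-inseparable reduction at~$\gp$. In suitable coordinates, $\bar F$ is the coordinatewise $d$th power map followed by a matrix in $\operatorname{GL}_{N+1}(k)$. The iterates of $\bar F$ have the same shape. If we pass to an iterate whose degree is a power of $\#k$, then the power map commutes with the matrix, so a further iterate makes the matrix trivial. Replacing $f$ by an iterate changes neither $\hhat_f$ nor the set of preperiodic varieties. We may therefore assume that
\[
  F_i\equiv x_i^q\pmod\gp,\quad\text{where $q=\deg f$ is a power of $\#k$.}
\]
Then $\bar f(C)=C$ for every subvariety $C$ of $\PP^N_k$, and we obtain maps $\phi,\delta:A_C\to A_C$ by setting
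\[
  \phi(g)=g\circ f\quad\text{and}\quad\delta(g)=\frac{\phi(g)-g^q}{\varpi}.
\]
For $g\in A_C$, let $\iota(g)$ be the least $i\ge0$ such that $\delta^i(g)$ is a unit, with $\iota(g)=\infty$ if there is no such $i$.

The next lemma shows that after enough iterations, the ideals $I_m(w,j)$ depend only on the component $C_w$.

\begin{lemma}
\label{lemma:recursion}
Let $a\ge0$ and $m\ge1$ be integers, and let $w\in\Sigma(V)$ satisfy $e_w\le q^a$. Then for all $g\in A_{C_w}$ and all $j\ge a+m-1$,
\[
  \min\bigl\{w(\phi^jg),m\bigr\}=\min\bigl\{\iota(g),m\bigr\}.
\]
In particular, $I_m(w,j)=\{g\in A_{C_w}:\iota(g)\ge m\}$.
\end{lemma}

\begin{proof}
If $g$ is a unit, then both sides are zero. So assume that $\iota(g)\ge1$. We use induction on $m$. For $m=1$, the congruence $\phi^jg\equiv g^{q^j}\pmod\varpi$ and the bound $w(g)\ge1/e_w\ge q^{-j}$ give $w(\phi^jg)\ge1$.

For $m\ge2$ we use the recursion
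\begin{equation}
  \label{eqn:recursion}
  \phi^jg=(\phi^{j-1}g)^q+\varpi\,\phi^{j-1}(\delta g).
\end{equation}
We have $\iota(\delta g)=\iota(g)-1$, and the induction hypothesis applies to $g$ and $\delta g$ with $(j-1,m-1)$ in place of $(j,m)$. If $\iota(g)<m$, then the second term in~\eqref{eqn:recursion} has valuation exactly $\iota(g)$, while the first has valuation at least $q\,\iota(g)>\iota(g)$. So $w(\phi^jg)=\iota(g)$. If $\iota(g)\ge m$, then the second term has valuation at least $m$, and the first has valuation at least $q(m-1)\ge m$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{theorem:lehmer}$]
Since $V$ is not preperiodic, we have $s\ge1$, and the varieties $V_j=f^j(V)$ are distinct. Let $r=N-s$, and put
\[
  D_j=\deg V_j\quad\text{and}\quad R_j=\frac{q^jD_j}{D}.
\]
Then $R_0=1$ and $R_j\to\infty$. The projection formula gives $D_{j+1}\le q^rD_j$, so $R_{j+1}\le q^NR_j$.

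Let $T\ge1$ be an integer, to be chosen at the end, and set
\[
  m=2^{N+2}T^s\quad\text{and}\quad t=mT.
\]
Let $b$ be the least integer such that
\begin{equation}
  \label{eqn:choiceb}
  b\ge m\quad\text{and}\quad R_b\ge2^{N+3}q^mt^s,
\end{equation}
and let $a=b-m$. We are going to apply Proposition~\ref{proposition:key} to
\[
  U=V_b\cup\cdots\cup V_{b+m-1},\qquad\Delta=D_b+\cdots+D_{b+m-1}.
\]
All of the special fibers $\bar V_j$ have the same components $C$, and the rings $A_C$ have dimension $s+1$. The colength of an intersection of ideals is at most the sum of their colengths. So in Lemma~\ref{lemma:localize} we may divide the valuations $w\in\Sigma(V)$ into two classes and add the resulting estimates.

We first consider the $w$ with $e_w\le q^a$. Let $C$ be a component lying under at least one of them. By Lemma~\ref{lemma:recursion}, the ideal $I'_C=I_m(w,j)$ is the same for all such $w$ over $C$ and all $j\ge b$. For every $j\ge b$, it therefore contains both $\varpi^m$ and the ideal of the closure of $V_j$. Hence
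\[
  \len(A_C/I'_C)\le m\mult_C(V_j)\quad\text{for every $j\ge b$.}
\]
We multiply by $\deg C$, sum over these $C$, and average over the $m$ values $b\le j<b+m$. By~\eqref{eqn:mult}, this gives
\[
  \sum_C\len(A_C/I'_C)\deg C\le\Delta.
\]
Since $(I'_C)^T\subset I_t(w,j)$, Lemma~\ref{lemma:power} shows that the contribution of the first class to $\ell_t(U)$ is at most
\begin{equation}
  \label{eqn:first}
  T^{s+1}\Delta=2^{-N-2}t\Delta.
\end{equation}

We next consider a valuation $w$ with $e_w>q^a$. Let
\[
  I''_w=\bigl\{g\in A_{C_w}:w(g)\ge q^{-a}\bigr\}.
\]
The ring $A_{C_w}/I''_w$ embeds in the quotient of the valuation ring of $w$ by the $\lceil e_w/q^a\rceil$th power of its maximal ideal, so
\[
  \len(A_{C_w}/I''_w)\le n_w\lceil e_w/q^a\rceil\le2n_we_wq^{-a}.
\]
For $j\ge a$, the congruence $\phi^jg\equiv g^{q^j}\pmod\varpi$ gives $I''_w\subset I_1(w,j)$, and hence $(I''_w)^t\subset I_t(w,j)$. By Lemma~\ref{lemma:power}, \eqref{eqn:mult} and~\eqref{eqn:choiceb}, the contribution of the second class is at most
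\begin{equation}
  \label{eqn:second}
  2t^{s+1}q^{-a}D=\frac{2t^{s+1}q^mD_b}{R_b}\le2^{-N-2}tD_b\le2^{-N-2}t\Delta.
\end{equation}

Adding~\eqref{eqn:first} and~\eqref{eqn:second}, we see that~\eqref{eqn:thin} holds. Each component of $U$ has essential minimum at most $q^{b+m}\muhat_f(V)$, so Proposition~\ref{proposition:key} gives
\begin{equation}
  \label{eqn:almost}
  mT\le c_2\bigl(\Delta q^{b+m}\muhat_f(V)+\log2\Delta\bigr).
\end{equation}

It remains to estimate $\Delta q^{b+m}$. If $b=m$, then $R_b\le q^{Nm}$. If $b>m$, then the minimality of $b$ gives $R_b\le2^{N+3}q^{N+m}t^s$. Since $t\le m^2$, in both cases $R_b\le e^{c_5m}$. We also have $\Delta\le mq^{rm}D_b$ and $q^bD_b=R_bD$. Therefore
\[
  \Delta\le\Delta q^{b+m}\le mq^{Nm}R_bD\le e^{c_6m}D,
\]
and~\eqref{eqn:almost} becomes
\[
  mT\le c_2e^{c_6m}D\muhat_f(V)+c_2\log2D+c_2c_6m.
\]
We now take $T=\lceil c_7(\log2D)^{1/(s+1)}\rceil$, with $c_7$ so large that
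\[
  T^{s+1}\ge4c_2\log2D\quad\text{and}\quad T\ge4c_2c_6.
\]
Each of the terms $c_2\log2D$ and $c_2c_6m$ is then at most $mT/4$. As $mT\ge2$, we conclude that
\[
  D\muhat_f(V)\ge c_2^{-1}e^{-c_6m}.
\]
Finally $m=2^{N+2}T^s\le c_8(\log2D)^{s/(s+1)}$, which proves the theorem.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Points of small canonical height}
\label{section:points}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{proof}[Proof of Corollary~$\ref{corollary:points}$]
(a) Enlarge $K$ so that $X$ is defined over $K$. Let $X_\epsilon$ be the Zariski closure of the set of points of $X$ with canonical height at most $\epsilon$. These closed sets decrease with $\epsilon$, so they are constant for small $\epsilon>0$. Each $K$-irreducible component of the limiting set has essential minimum zero, and so it is preperiodic by Theorem~\ref{theorem:bogomolov}.

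(b) If $f^j(P)=Q$, then $\hhat_f(P)=d^{-j}\hhat_f(Q)$. So for each $\epsilon>0$, only finitely many iterated preimages of $Q$ have height greater than $\epsilon$. Since $\dim V\ge1$, it follows that $\muhat_f(V)=0$, and Theorem~\ref{theorem:bogomolov} applies.

(c) The Galois orbit of $P$ is a non-preperiodic $K$-variety of degree $D$, codimension $N$ and essential minimum $\hhat_f(P)$. Now use Theorem~\ref{theorem:lehmer}.

(d) By Lemma~\ref{lemma:northcott}, there is a hyperplane $H$ over $K$ with $\muhat_f(H)>0$. Let $H_j$ be a $K$-irreducible component of $f^{-j}(H)$. Then
\[
  \deg H_j\le d^j\quad\text{and}\quad\muhat_f(H_j)=d^{-j}\muhat_f(H)>0.
\]
So the $H_j$ are distinct and not preperiodic, and $\deg(H_j)\muhat_f(H_j)\le\muhat_f(H)$. Their degrees tend to infinity, again by Lemma~\ref{lemma:northcott}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
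\section{Higher codimension and composite degree}
\label{section:questions}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Replacing the exponential factor in Theorem~\ref{theorem:lehmer} by a constant would include Lehmer's original problem as the case $f(x)=x^2$. We close with two other questions that our method does not answer.

The examples in Corollary~\ref{corollary:points}(d) are hypersurfaces. In higher codimension, the results for tori in~\cite{AD99} suggest a better exponent.

\begin{question}
In Theorem~\ref{theorem:lehmer}, suppose further that $\bigcup_jf^j(V)$ is Zariski dense in $\PP^N$. Is it true that $\muhat_f(V)\gg_\epsilon D^{-1/s-\epsilon}$?
\end{question}

The obstacle is that the degrees $D_j$ may decrease for many steps. The choice~\eqref{eqn:choiceb} controls the product $q^bD_b$, but one would need to control $q^bD_b^{1/s}$.

When $d$ is not a prime power, the reduction of $f$ moves the components of $\bar V$. The varieties $f^j(V)$ then need not lie in a common tube, and the proof of Theorem~\ref{theorem:bogomolov} has to end with Northcott's theorem.

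\begin{question}
Let $f$ have maximally inseparable reduction and arbitrary degree. Is there an exponent $\kappa$ such that $\muhat_f(V)\gg(\deg V)^{-\kappa}$ for all non-preperiodic $K$-varieties $V$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AD99}
F.~Amoroso and S.~David, Le probl\`eme de Lehmer en dimension sup\'erieure, \emph{J. Reine Angew. Math.} 513 (1999), 145--179.

\bibitem{AD00}
F.~Amoroso and S.~David, Minoration de la hauteur normalis\'ee des hypersurfaces, \emph{Acta Arith.} 92 (2000), 339--366.

\bibitem{Ba}
M.~Baker, A lower bound for average values of dynamical Green's functions, \emph{Math. Res. Lett.} 13 (2006), 245--257.

\bibitem{BZ}
E.~Bombieri and U.~Zannier, Algebraic points on subvarieties of $\mathbb G_m^n$, \emph{Internat. Math. Res. Notices} (1995), 333--347.

\bibitem{Bu}
A.~Buium, Geometry of $p$-jets, \emph{Duke Math. J.} 82 (1996), 349--367.

\bibitem{CS}
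G.~Call and J.~H. Silverman, Canonical heights on varieties with morphisms, \emph{Compositio Math.} 89 (1993), 163--205.

\bibitem{CaS}
D.~C. Cantor and E.~G. Straus, On a conjecture of D.~H. Lehmer, \emph{Acta Arith.} 42 (1982), 97--100.

\bibitem{Ch}
M.~Chardin, Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique, \emph{Bull. Soc. Math. France} 117 (1989), 305--318.

\bibitem{DH}
S.~David and M.~Hindry, Minoration de la hauteur de N\'eron--Tate sur les vari\'et\'es ab\'eliennes de type C.M., \emph{J. Reine Angew. Math.} 529 (2000), 1--74.

\bibitem{Do}
E.~Dobrowolski, On a question of Lehmer and the number of irreducible factors of a polynomial, \emph{Acta Arith.} 34 (1979), 391--401.

\bibitem{DFR}
R.~Dujardin, C.~Favre and M.~Ruggiero, On the dynamical Manin--Mumford conjecture for plane polynomial maps, preprint, 2023.

\bibitem{Fak03}
N.~Fakhruddin, Questions on self maps of algebraic varieties, \emph{J. Ramanujan Math. Soc.} 18 (2003), 109--122.

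\bibitem{Fak14}
N.~Fakhruddin, The algebraic dynamics of generic endomorphisms of $\PP^n$, \emph{Algebra Number Theory} 8 (2014), 587--608.

\bibitem{Fu}
W.~Fulton, \emph{Intersection Theory}, second edition, Springer, 1998.

\bibitem{Ga}
A.~Galateau, Le probl\`eme de Bogomolov effectif sur les vari\'et\'es ab\'eliennes, \emph{Algebra Number Theory} 4 (2010), 547--598.

\bibitem{GZ}
T.~Gauthier and Y.~Zhang, The dynamical Manin--Mumford conjecture for automorphisms of H\'enon type, arXiv:2611.28843.

\bibitem{GNY}
D.~Ghioca, K.~D. Nguyen and H.~Ye, The dynamical Manin--Mumford conjecture and the dynamical Bogomolov conjecture for endomorphisms of $(\PP^1)^n$, \emph{Compos. Math.} 154 (2018), 1441--1472.

\bibitem{GTZ}
D.~Ghioca, T.~J. Tucker and S.~Zhang, Towards a dynamical Manin--Mumford conjecture, \emph{Int. Math. Res. Not.} (2011), 5109--5122.

\bibitem{HS}
P.~Habegger and H.~Schmidt, Dynamical canonical heights and finite trees, arXiv:2608.00774.

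\bibitem{JY}
Z.~Ji and J.~W. Yap, Non-archimedean rigidity and the uniform dynamical Manin--Mumford for $(\PP^1)^n$, arXiv:2610.40152.

\bibitem{Lo}
N.~R. Looper, Arakelov--Green's functions for dynamical systems on projective varieties, preprint, 2024.

\bibitem{MS}
A.~Medvedev and T.~Scanlon, Invariant varieties for polynomial dynamical systems, \emph{Ann. of Math.} 179 (2014), 81--177.

\bibitem{Me1}
J.~Mello, Dobrowolski-type lower bounds for canonical heights of polynomials of Frobenius type, arXiv:2611.32713.

\bibitem{Me2}
J.~Mello, An elliptic Lehmer bound of exponent one at a supersingular prime, arXiv:2611.32749.

\bibitem{SS}
A.~Salerno and J.~H. Silverman, Integrality properties of B\"ottcher coordinates for one-dimensional superattracting germs, \emph{Ergodic Theory Dynam. Systems} 40 (2020), 248--271.

\bibitem{ADS}
J.~H. Silverman, \emph{The Arithmetic of Dynamical Systems}, Graduate Texts in Mathematics 241, Springer, 2007.

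\bibitem{Ul}
E.~Ullmo, Positivit\'e et discr\'etion des points alg\'ebriques des courbes, \emph{Ann. of Math.} 147 (1998), 167--179.

\bibitem{Xie}
J.~Xie, Algebraic dynamics of the lifts of Frobenius, \emph{Algebra Number Theory} 12 (2018), 1715--1748.

\bibitem{ZhTori}
S.~Zhang, Positive line bundles on arithmetic varieties, \emph{J. Amer. Math. Soc.} 8 (1995), 187--221.

\bibitem{Zh95}
S.~Zhang, Small points and adelic metrics, \emph{J. Algebraic Geom.} 4 (1995), 281--300.

\bibitem{Zh98}
S.~Zhang, Equidistribution of small points on abelian varieties, \emph{Ann. of Math.} 147 (1998), 159--165.

\bibitem{Zh06}
S.~Zhang, Distributions in algebraic dynamics, in \emph{Surveys in Differential Geometry}, vol.~10, International Press, 2006, 381--430.

\end{thebibliography}

\end{document}
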